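# The optimal recourse tradeoff for online metric matching is inverse Ackermann

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online metric matching with recourse, requests arrive one by one and must be matched to $n$ given servers. Earlier requests may be reassigned. We show that, for every $\rho$ above an absolute constant, the best competitive ratio achievable in general metrics with $\rho$ amortized reassignments per request is $\Theta(\alpha(\rho,n))$, where $\alpha$ is a two-parameter inverse Ackermann function. The upper bound is deterministic, and the lower bound holds for randomized algorithms. In particular, a constant ratio is achievable with $O(\log^* n)$ recourse but not with constant recourse. The best previous bound in general metrics was ratio $O(\log n)$ with recourse $O(\log n)$. Our algorithm is built on the moving virtual servers that Kuo introduced for matching with delays.

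## 1. Introduction

There are $n$ servers in a metric space with distance $d$, and at most $n$ requests arrive one at a time. After the $t$-th arrival, the algorithm must hold a matching of all $t$ requests to distinct servers.

- It is *$c$-competitive* if, for every $t$, this matching has total length at most $c\cdot\mathrm{OPT}_t$, where $\mathrm{OPT}_t$ is the optimum for the first $t$ requests.
- It has *amortized recourse $\rho$* if, for every $t$, it makes at most $\rho t$ reassignments during the first $t$ arrivals.

For randomized algorithms, both guarantees are in expectation on each fixed input.

### Previous results

Without recourse, the optimal deterministic ratio is $2n-1$ [8, 9]. The randomized ratio is $O(\log^2 n)$ [2] and $\Omega(\log n)$.

For **general metrics**, Gupta, Krishnaswamy and Sandeep [6] obtained ratio $O(\log n)$ with recourse $O(\log n)$. With constant recourse, their tradeoff gives a polynomial ratio. They also showed that a deterministic algorithm that reassigns *each* request $O(1)$ times cannot have ratio $o(\log n)$. That lower bound does not apply to amortized recourse.

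On the **line**, a constant ratio with $O(\log n)$ recourse was obtained in [6] and by Megow and Nölke [12]. Harada [7] recently obtained ratio $3+\varepsilon$ with recourse $O_\varepsilon(\sqrt{\log n})$. That paper also reports a recent result with ratio $1+\varepsilon$ and recourse $O_\varepsilon(\log n)$.

To our knowledge, it was open whether polylogarithmic recourse permits a constant ratio in general metrics. It was also open whether constant recourse does.

### New results

Write $f^{(q)}$ for the $q$-fold iterate of $f$. Define
$$A_0(x)=x+1,\qquad A_{k+1}(x)=A_k^{(x+1)}(x),\qquad \alpha(\rho,n)=\min\{k\ge1: A_k(\rho)\ge n\}.$$
Each $A_k$ is increasing, $A_1(x)=2x+1$, and $A_2(x)\ge2^x$. For $x\ge1$ we have $A_{k+1}(x)\ge A_k(A_k(x))>A_k(x)$. Logarithms are base 2, and all hidden constants are absolute.

**Theorem 1.** There is a constant $\rho_0$ such that, for all integers $\rho\ge\rho_0$ and $n\ge1$, there is a deterministic $O(\alpha(\rho,n))$-competitive algorithm with amortized recourse $\rho$ in every metric space.

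**Theorem 2.** For all integers $\rho,n\ge1$, every randomized algorithm with amortized recourse $\rho$ on instances with at most $n$ servers has competitive ratio $\Omega(\alpha(\rho,n))$.

Thus $O(\log^*n)$ recourse gives a constant ratio, as does the inverse of any fixed $A_k$. This improves the known recourse even on the line, although our constant ratio is much larger than those known there. With a sufficiently large constant recourse, the optimal ratio is $\Theta(\alpha(1,n))$.

### Approach

Raghvendra's Robust Matching algorithm [13] maintains an auxiliary matching using augmenting paths in which inserted edges count more than removed ones. Kuo [10] (see also [11]) gave each request a *virtual server* that moves away from it over time. An augmenting path may end at the virtual server of any request, and a request waits until a real server becomes the cheaper option.

Our problem has no delays, so we move the virtual servers according to a different clock, which measures how *scarce* the nearby free servers are. A request assigned to its virtual server then has spare servers nearby, and can be seated on one of them provisionally (Section 5).

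The main lemma shows that, at each scale of the clock, the auxiliary matching changes by total length $O(\mathrm{OPT})$ (Section 4). These changes can be summarized by shortcuts whose number decays geometrically with the scale. An Ackermann tree over the scales then schedules when shortcuts are re-optimized (Section 6).

Re-optimizing in batches goes back to [6, 7, 12]. Our notion of scarcity is related to the server necessities of [3]. The summation in Section 5 is modeled on the analysis of greedy with spare capacity in [1]. The Ackermann recursions resemble those for range queries [14].

## 2. Reduction to a known budget

**Proposition 3.** Let $B>0$ and positive integers $m,k,\rho$ be given, with $A_k(\rho)\ge\log m+20$. Suppose at most $m$ requests arrive, and that all of them can be matched at total cost at most $B$. Then a deterministic online algorithm maintains a matching of cost $O(kB)$ with $O(\rho m)$ reassignments in total.

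*Proof of Theorem 1 from Proposition 3.* While $\mathrm{OPT}_t=0$, match each request permanently to a server at its own location. Afterwards, let phase $i\in\mathbb Z$ consist of the times with $4^{i-1}<\mathrm{OPT}_t\le4^i$. We maintain that, when phase $i$ starts, all earlier requests are permanently matched at total cost at most $4^i$.

From each request of phase $i$, follow optimal and permanent edges alternately until reaching a server that is not permanently matched. These paths are disjoint. So the requests of the phase can be matched to the remaining servers at cost at most $B=2\cdot4^i$.

Run Proposition 3 on those servers with $k=\alpha(\rho,n)+21$, starting from $m=1$. Whenever the number of requests in the phase exceeds $m$, double $m$ and rerun the phase internally. The hypothesis on $k$ holds because $m\le2n$. When the phase ends, match its requests optimally and permanently to the remaining servers. The permanent cost is then at most $3\cdot4^i\le4^{i+1}$, as required.

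The ratio is $O(\alpha(\rho,n))$ and the amortized recourse is $O(\rho)$. Finally, $A_{k+1}(x)\ge A_k(2x)$ for $k,x\ge1$, so $\alpha(x,n)\le\alpha(2x,n)+1$. We may therefore divide $\rho$ by the hidden constant. ∎

Sections 3–6 prove Proposition 3. Rescale distances so that $B=m$. Fix a matching $M^*$ of all the requests with cost at most $m$, and put
$$\kappa=10^{-5},\qquad H=8m/\kappa .$$
Then $\log H<A_k(\rho)$. Requests and servers are distinct vertices even when they share a location.

## 3. The auxiliary process

The process maintains a partial matching $M$ and a value $y(x)\ge0$ for each vertex. All values start at zero, including those of future requests, and never decrease.

A server is *free* if it is not matched in $M$. A matched server never becomes free again. A request assigned to its virtual server is unmatched in $M$ and is represented by a *token*, whose *weight* is a power of two.

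### The clock

When a token of weight $w$ is created at request $r$, it creates five *claims* of weight $w$. These are adjacent to all free servers at distance less than $w$ from $r$. Claims are never deleted, even when their token is removed.

For $w=2,4,8,\dots$, let $G_w$ be the bipartite graph between the claims of weight at least $w$ and the free servers. A free server is *$w$-scarce* if every maximum matching of $G_w$ covers it. Its *price* $p(s)$ is the largest such $w$, or $1$ if there is none. The clock at a point $x$ is
$$h(x)=\min\Big\{H,\ \min_{s\text{ free}}\big(p(s)+d(x,s)\big)\Big\}.$$
It is 1-Lipschitz, takes values in $[1,H]$, and satisfies $h(s)\le p(s)$ for free $s$. The virtual server of request $r$ has cost $\kappa h(r)$.

**Lemma 4.**

(a) A free server $s$ is $w$-scarce if and only if $p(s)\ge w$. Prices and the clock never decrease.

(b) For $w=2,4,\dots$, the number of servers that have price at least $w$ when they become matched is at most the total number of claims of weight at least $w$.

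*Proof.* (a) It suffices to show that the property "every maximum matching covers $s$" survives deleting another server and adding a claim. For deletion, this follows because the maximum matching size is submodular in the set of servers.

Now suppose that, after a claim is added, some maximum matching $N$ misses $s$. If the maximum size increased, removing the new claim's edge from $N$ gives an old maximum matching that misses $s$.

Otherwise use the Mendelsohn–Dulmage theorem [5]: if a set on one side of a bipartite graph and a set on the other side can each be covered by a matching, then one matching covers both. Apply it to the claims covered by an old maximum matching and the servers covered by $N$. The resulting matching is maximum, so it covers exactly these vertices. Again it is an old maximum matching that misses $s$.

(b) Removing a $w$-scarce server lowers the maximum matching size of $G_w$ by one. Only a new claim can raise this size, and it does so by at most one. ∎

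### Searches

We maintain four invariants.

- **(I1)** $y(r)-y(s)\le2d(r,s)$ for every request $r$ and server $s$.
- **(I2)** $y(r)-y(s)\ge d(r,s)$ for $(r,s)\in M$.
- **(I3)** $y(s)=0$ for free $s$.
- **(I4)** $y(r)\le\kappa h(r)$ for every request $r$.

A *step* is the following search from an unmatched request $a$. The clock is held fixed during the step and recomputed afterwards.

1. Direct $r\to s$ if $(r,s)\notin M$ and (I1) is tight. Direct $s\to r$ if $(r,s)\in M$ and (I2) is tight. Let $T$ be the set reachable from $a$.
2. Raise $y$ uniformly on $T$, enlarging $T$ as constraints become tight. Stop as soon as $T$ contains a vertex $z$ that is a free server or a request with (I4) tight.
3. Take a simple directed path from $a$ to $z$, possibly with $z=a$. Insert its request-to-server edges into $M$ and remove its other edges.
4. If $z$ is a request, it is now unmatched. Create a token at $z$ with *level* $j=\lfloor\log h(z)\rfloor$ and weight $2^{j+2}$.

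A matched request enters $T$ only through its own server, so raising $y$ preserves the invariants. Inserted edges satisfy (I2). The set $T$ only grows, and (I4) forces the search to stop.

Each arrival starts a *round*. First run a step from the new request. Then, while some token of weight $w$ at a request $r$ has $h(r)\ge w$, remove that token and run a step from $r$. Each request has at most one token of each level over the whole run, so there are finitely many steps.

Every edge $(r,s)$ of $M$ or of a search path satisfies
$$d(r,s)+y(s)\le y(r)\le\kappa h(r).\tag{1}$$
Hence $|h(r)-h(s)|\le\kappa h(r)$ on these edges. Together with (I3), inequality (1) also gives $y(s)\le\kappa h(s)$ for every server.

Summing (I1) over $M^*$ gives $\sum_r y(r)-\sum_s y(s)\le2m$. A token of weight $w$ at $r$ has $y(r)\ge\kappa w/4$. Writing $d(M)$ for the total length of $M$, (I2) and (I3) therefore give
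$$d(M)\le2m,\qquad \sum_{\text{current tokens }v}w_v\le H.\tag{2}$$

### Private servers

The assignment in the next lemma depends on the future and is used only in the analysis.

**Lemma 5.** At the end of each round, the claims of the current tokens can be assigned distinct adjacent free servers, called their *private servers*. This can be done so that a claim of weight $w$ changes its private server at most $\log w$ times.

*Proof.* Consider only the states at the ends of rounds. Let $p(c)$ be the least price of a neighbor of claim $c$, or $\infty$ if there is none. It never decreases. A current token of weight $w$ at $r$ has $h(r)<w\le H$, so its claims have $p(c)<w$.

For $\theta=1,2,4,\dots$, let $C_\theta$ be the set of all claims of weight greater than $\theta$ with $p(c)=\theta$. Fix a maximum matching of $G_{2\theta}$. The servers that are not $2\theta$-scarce are exactly those reachable by an even alternating path from an uncovered server. So every claim adjacent to such a server is matched to such a server. In particular, $C_\theta$ is matched into servers of price at most $\theta$, and hence of price exactly $\theta$.

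The rounds in which $c\in C_\theta$ form an interval, which we call an *epoch*. Throughout the epoch, assign to $c$ the server it is matched to in the epoch's last round. During the whole epoch this server is free and has price exactly $\theta$. Indeed, its price is at least $p(c)=\theta$, and at most its price in the last round.

Suppose two overlapping epochs receive the same server. Then they have the same $\theta$, and they cannot end in the same round. In the round after the earlier one ends, its claim has no neighbor of price $\theta$. But the later epoch requires the shared server still to be free with price $\theta$, a contradiction.

Finally, a claim of weight $w$ has at most $\log w$ epochs. ∎

## 4. Each level costs $O(m)$

Number the steps $t=1,2,\dots$. Let $h_t$ be the clock used in step $t$, and put $\ell_t(x)=\lfloor\log h_t(x)\rfloor$. Let $M_t,y_t$ be the state after step $t$, and put $\Delta_ty=y_t-y_{t-1}$.

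A *flip* is an insertion or removal of an edge $(r,s)$. Its *level* is $\ell_t(r)$. Its sign $\sigma$ is $+1$ for an insertion and $-1$ for a removal. Let $X_j$ be the total length of all flips of level $j$. Let $N_j$ be the number of tokens of level $j$ ever created.

For a threshold $\tau$, let $t(x)$ be the last step with $h_t(x)<\tau$, or $0$ if there is none. Define
$$\Phi(\tau)=\sum_r d\big(r,M_{t(r)}(r)\big),$$
where unmatched requests contribute zero. This is the cost of a snapshot in which each request is observed at its own time $t(r)$.

**Lemma 6.** For every $j\ge0$, each of $X_j$, $2^jN_j$ and $\Phi(2^j)$ is $O(m)$. For every integer $i$, the number $P_i$ of steps $t$ whose endpoint $z$ has $\ell_t(z)\ge i$ is $O(m/2^i)$.

*Proof.* Let $\Phi_j$ be the mean of $\Phi(\tau)$ for $\tau$ uniform in $(2^j,2^{j+1}]$. It is zero for $j<0$. Put
$$X=\max_jX_j,\qquad Y=\max_j\max\{\Phi_j,\ \kappa2^jN_j\}.$$
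Both are finite. We bound each in terms of the other.

An edge counted in $\Phi(2^j)$ is either also counted in $\Phi(\tau)$ or removed by a flip of level $j$. Hence
$$\Phi(2^j)\le X+Y.\tag{3}$$

At most $\sum_{l\ge i}N_l$ of the steps counted by $P_i$ end at a request. For $i\ge1$, Lemma 4(b) shows that at most $5\sum_{l\ge i-2}N_l$ end at a server. For $i\le0$, at most $m$ do. Thus
$$P_i\le2^{-i}(m+42Y/\kappa).\tag{4}$$

**Bounding $Y$.** Fix $j\ge0$ and take $\tau$ uniform in $(2^j,2^{j+1}]$. Put $\chi_t(x)=\mathbf 1[h_t(x)<\tau]$. Since $h_t$ is 1-Lipschitz,
$$\mathbb E\,|\chi_t(r)-\chi_t(s)|\le d(r,s)/2^j.\tag{5}$$
Define
$$\hat y(x)=y_{t(x)}(x)=\sum_t\chi_t(x)\Delta_ty(x),\qquad D=\sum_r\hat y(r)-\sum_s\hat y(s).$$

We first bound $D$ from above. Let $(r,s)\in M^*$. If $d(r,s)\ge2^j$, then $\hat y(r)\le\kappa2^{j+1}\le2d(r,s)$. Otherwise, (I1) at time $t(r)$ gives
$$\hat y(r)-\hat y(s)\le2d(r,s)+\sum_t\big(\chi_t(r)-\chi_t(s)\big)\Delta_ty(s).$$
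A term can be positive only if $h_t(r)<2^{j+1}$, and then $y_t(s)\le\kappa h_t(s)\le3\kappa2^j$. Since $y$ is nondecreasing, (5) bounds the expected sum by $3\kappa\, d(r,s)$. Summing over $M^*$ gives
$$\mathbb E D\le3m.\tag{6}$$

Next we bound $D$ from below. Let $q_t(r)=y_t(M_t(r))$, or $0$ if $r$ is unmatched. A token of level $j-1$ at $r$ is created while $h(r)<2^j$ and persists while $h(r)<2^{j+1}$. So it is present at time $t(r)$, and $\hat y(r)\ge\kappa2^{j-1}$. Applying (I2) to the requests that are matched at their times $t(r)$ gives
$$D\ge\Phi(\tau)+\kappa2^{j-1}N_{j-1}-\mathrm{Err},\qquad 
\mathrm{Err}=\sum_s\hat y(s)-\sum_rq_{t(r)}(r).\tag{7}$$

Step $t$ contributes $\sum_s\chi_t(s)\Delta_ty(s)-\sum_r\chi_t(r)\big(q_t(r)-q_{t-1}(r)\big)$ to $\mathrm{Err}$. This equals
$$\sum_{(r,s)\in M_{t-1}}\big(\chi_t(s)-\chi_t(r)\big)\Delta_ty(s)\;+\sum_{\text{flips }(r,s)\text{ of step }t}\sigma\,\big(\chi_t(s)-\chi_t(r)\big)y_t(s).\tag{8}$$
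Two facts justify the equality. First, only servers matched in $M_{t-1}$ are raised. Second, $\sum_{\text{flips}}\sigma\chi_t(s)y_t(s)=0$, because each server on the path has one insertion and one removal, except a free endpoint, whose value is zero.

By (1), a term of (8) vanishes unless $|\ell_t(r)-j|\le1$. In that case $y_t(s)\le4\kappa2^j$. By (5), the second sums in (8) contribute at most $4\kappa\cdot3X$ in expectation over all steps.

For the first sums, consider one uninterrupted stay of an edge $(r,s)$ in $M$. By (5) and the monotonicity of $y(s)$, it contributes at most $4\kappa\,d(r,s)$ in expectation. If it contributes at all, then either it ends with a flip of level $j-1$, $j$ or $j+1$, or it is counted in $\Phi(2^{j+2})$. By (3), these stays contribute at most $4\kappa(4X+Y)$.

So $\mathbb E\,\mathrm{Err}\le28\kappa X+4\kappa Y$. Combining (6) and (7) and maximizing over $j$ gives
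$$Y\le3m+28\kappa X+4\kappa Y.\tag{9}$$

**Bounding $X$.** Fix $j\ge0$. Take $\tau$ uniform in $(2^{j-1},2^j]$ and $\tau'$ uniform in $(2^{j+1},2^{j+2}]$. In step $t$, put $g(x)=\Pr[\tau\le h_t(x)<\tau']$. This function is $2^{1-j}$-Lipschitz, equals $1$ at level $j$, and vanishes outside levels $j-1,j,j+1$.

Let $\mathrm{In}$ and $\mathrm{Out}$ be the sums of $g(r)d(r,s)$ over all insertions and all removals, respectively. An edge removed while $\tau\le h(r)<\tau'$ was either inserted under the same condition or is counted in $\Phi(\tau)$. Hence $\mathrm{Out}\le\mathrm{In}+Y$, and
$$X_j\le\mathrm{In}+\mathrm{Out}\le2(2\,\mathrm{In}-\mathrm{Out})+3Y.\tag{10}$$

Consider a search path from $a$ to $z$. All its edges are tight, so its contribution to $2\,\mathrm{In}-\mathrm{Out}$ is
$$\sum\sigma\,g(r)\big(y(r)-y(s)\big)=g(a)y(a)-g(z)y(z)+\sum\sigma\big(g(s)-g(r)\big)y(s),$$
where the sums run over the path. By (I4),
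$$g(a)y(a)\le4\kappa2^jg(a)\le4\kappa2^j\Big(g(z)+\sum|g(s)-g(r)|\Big).$$
By (1), $g(r)\ne g(s)$ only for flips with level in $[j-2,j+2]$, and these have $y(s)\le8\kappa2^j$. So the path contributes at most $4\kappa2^jg(z)$ plus $24\kappa$ times the length of its flips at those five levels. Summing over all paths and using (4),
$$2\,\mathrm{In}-\mathrm{Out}\le4\kappa2^jP_{j-1}+120\kappa X\le8\kappa m+336Y+120\kappa X.$$

Now (10) gives $X\le16\kappa m+675Y+240\kappa X$, so $X\le m+700Y$. Substituting in (9) with $\kappa=10^{-5}$ gives $Y\le4m$. Hence $X=O(m)$, and (3) and (4) finish the proof. ∎

## 5. Seating the tokens

In the output, each token must *hold* its own free server. These choices do not affect the auxiliary process, in which a held server remains free. Call a free server *vacant* if no token holds it. Let $d_v$ be the distance from token $v$ to the server it holds.

To *place* a token, give it the nearest vacant server and reset its *credit* to zero. A vacant server exists because there are no more requests than servers.

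At the end of each round, do the following.

1. Removed tokens give up their servers. A token whose server is no longer free loses it.
2. Place each token that has no server.
3. While $W=\sum_vd_v$ exceeds $5H$, let each token $v$ gain credit at rate $d_v$. When a token's credit reaches $1$, it gives up its server and is placed again. Call this a *repair*.

**Lemma 7.** The procedure terminates with $W\le5H$. It makes $O(m)$ placements over the whole run.

*Proof.* Use the private servers of Lemma 5. There is a *link* from token $u$ to token $v$ if $u$ holds the private server of one of $v$'s claims. Each token has at most one outgoing link. The link *breaks* when $u$ gives up or loses the server, when $v$ is removed, or when that claim changes its private server.

Consider any finite part of the run, containing $R$ repairs. By Lemmas 5 and 6, the number of breaks is at most
$$R+m+\sum_jO(j+2)N_j=R+O(m).\tag{11}$$

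Just before a token $v$ is placed, it has no outgoing link. So the tokens that can reach $v$ along links form a tree rooted at $v$. Record this tree.

Choose a random branch as follows. Start at $v$ and pick one of its five private servers uniformly. Stop if it is vacant, and otherwise continue in the same way from its holder. A given token at depth $e$ is visited with probability $5^{-e}$. Every branch $v,u_1,\dots,u_e$ ends at a vacant server, so the placement satisfies
$$d_v\le w_v+\sum_{i=1}^e(d_{u_i}+w_{u_i}).\tag{12}$$

Until $v$ next gives up or loses its server, let $\delta_v$ be the probability that some link of the random branch has broken since the placement. It starts at zero and never decreases.

On an unbroken branch, (12) still holds with the current distances. For each token $u$ and each $e\ge1$, at most one token is reached from $u$ by following $e$ unbroken links. Take the expectation of (12) restricted to unbroken branches, and sum over $v$. Using (2) and $\sum_{e\ge1}5^{-e}=1/4$, we get
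$$\sum_v(1-\delta_v)d_v\le H+\tfrac14(W+H).$$
While credit is being issued, $W>5H$, and therefore
$$\sum_v\delta_vd_v\ge W/2.\tag{13}$$

By the same uniqueness property, one break increases $\sum_v\delta_v$ by at most $1/4$. By (11), the final values of $\delta_v$, summed over all placements, total at most $(R+O(m))/4$.

Each placement receives at most one unit of credit, and $\delta_v$ is nondecreasing. So (13) shows that the total credit issued is at most twice this sum. Each repair uses one unit of credit. Thus $R\le(R+O(m))/2$, which gives $R=O(m)$ and proves termination.

Apart from repairs, there are at most $m+\sum_jN_j=O(m)$ placements. ∎

## 6. Following $M$ with few changes

The *boundary* of an arc $x\to x'$ is the formal difference $[x]-[x']$. Boundaries add over multisets of arcs. We regard the edges of $M$ as arcs from requests to servers.

For a boundary $\mu$, let $\|\mu\|$ be the cost of an optimal matching of its positive part to its negative part. By the triangle inequality, this is the least total length of any multiset of arcs with boundary $\mu$. Hence $\|\cdot\|$ is symmetric and subadditive. Moreover, any $q$ arcs with boundary $\mu$ can be replaced by at most $q$ arcs with the same boundary and total length $\|\mu\|$. We call this *re-optimizing* them.

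### Shortcuts

Cut each search path into pieces as follows. A piece starting at $x$ ends at the first vertex $x'$ with $h(x')\notin(h(x)/2,\,2h(x))$, or at the end of the path. For this piece, emit the *shortcut* $x\to x'$ with *label* $\ell_t(x)$.

The boundary of a shortcut is the signed sum of the boundaries of the flips in its piece. So all shortcuts emitted so far have the same total boundary as $M$.

By (1), every vertex of a piece has level within $2$ of its label. A piece with label $j$ either has length at least $2^{j-1}$ or is the last piece of a step counted by $P_{j-2}$. Lemma 6 therefore gives
$$\#\{\text{shortcuts with label }j\}=O(m/2^j).\tag{14}$$

For an interval $I$ of levels, let $c_I(t)$ be the total length of the edges $(r,s)\in M_t$ with $\ell_t(r)\in I$. For an integer $e\ge0$, let $\Psi_e(t',t]$ be the total length, over the steps $u\in(t',t]$, of

- the flips with level in $[e-2,e+2]$, and
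- the edges $(r,s)\in M_{u-1}$ with $\ell_{u-1}(r)<e\le\ell_u(r)$.

These quantities can be computed online. The edges of the second kind are counted in $\Phi(2^e)$. So by Lemma 6, each $\Psi_e$ totals $O(m)$ over the whole run.

**Lemma 8.** Let $\mu$ be the boundary of the shortcuts with labels in $I=[a,b)$ emitted during $(t',t]$. Then
$$\|\mu\|\le c_I(t')+c_I(t)+\Psi_a(t',t]+\Psi_b(t',t].$$

*Proof.* Consider the edges of $M$ whose requests have level in $I$. Between $t'$ and $t$, their boundary changes by an amount of norm at most $c_I(t')+c_I(t)$. The change comes from flips with level in $I$ and from edges whose level rises past $a$ or $b$.

On the other hand, $\mu$ is the signed sum of the flips whose piece has its label in $I$. If exactly one of a flip's level and its piece's label lies in $I$, then its level is within $2$ of $a$ or $b$. So every term in the difference between the two sums is counted by $\Psi_a$ or $\Psi_b$. ∎

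### The tree of levels

Define rooted trees $T_i(a)$ whose nodes are the integers in an interval $[a,E_i(a))$. The tree $T_0(a)$ is the single node $a$. The tree $T_{i+1}(a)$ has root $a$ and $a+\rho$ child subtrees $T_i(a_1),T_i(a_2),\dots$, where $a_1=a+1$ and $a_{l+1}=E_i(a_l)$. Thus
$$E_0(a)=a+1,\qquad E_{i+1}(a)=E_i^{(a+\rho)}(a+1).$$
By induction $E_i\ge A_i$. Also $E_{k+1}(0)=E_k^{(\rho)}(1)\ge E_k(\rho)>\log H$.

Take $T_{k+1}(0)$ and discard the nodes larger than $\log H$. Each level is then exactly one node, and the depth is at most $k+1$.

Let $I_a$ be the half-open interval of levels in the subtree of $a$. The *cut points* of $a$ are the endpoints of $I_a$ and of its children's intervals. There are at most $a+\rho+2$ of them. Put $\varepsilon_a=m/(a+1)^2$.

Node $a$ stores a *block* of arcs, a *pending list* of arcs, and a time $t_a$. Initially the block and list are empty and $t_a=0$. A new shortcut with label $a$ joins the pending list of $a$.

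To *rebuild* $a$, remove all arcs stored in its subtree, re-optimize them, and store the result as the block of $a$. Then set $t_b$ to the current time for every $b$ in the subtree.

After each step $t$, rebuild nodes $a$ that satisfy either of the following conditions, until none does:

- **(i)** $\sum_{e}\Psi_e(t_a,t]>\varepsilon_a$, where $e$ ranges over the cut points of $a$;
- **(ii)** $c_{I_a}(t)<c_{I_a}(t_a)-\varepsilon_a$.

The pending list of $a$ always consists of the shortcuts with label $a$ emitted after $t_a$. If $a$ has parent $b$, its block has the same boundary as the shortcuts with labels in $I_a$ emitted during $(t_b,t_a]$, and has at most as many arcs. The same holds for the root with $0$ in place of $t_b$.

**Lemma 9.** After each step, the stored arcs have total length $O(km)$. Over the whole run, $O(\rho m)$ arcs are inserted or deleted.

*Proof. Length.* Neither (i) nor (ii) holds at any node. So the pending list of $a$ has length at most $\Psi_a(t_a,t]\le\varepsilon_a$. The root block has the boundary of an earlier value of $M$, so its length is at most $2m$. By Lemma 8, the blocks of the children of a node $b$ have total length at most
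$$c_{I_b}(t_b)+\sum_{a\text{ child of }b}c_{I_a}(t_a)+2\varepsilon_b .$$
Sum these bounds and use $c_{I_a}(t_a)\le c_{I_a}(t)+\varepsilon_a$. The total length is at most
$$2m+2\sum_ac_{I_a}(t)+5\sum_a\varepsilon_a .$$
Each level lies in at most $k+2$ of the intervals $I_a$, and $\sum_a\varepsilon_a\le2m$. By (2), the total is $O(km)$.

*Changes.* Each $\Psi_e$ totals $O(m)$, so node $a$ has $O(\rho(a+1)^3)$ rebuilds of type (i).

A rebuild of type (ii) lowers the number $c_{I_a}(t_a)\in[0,2m]$ by more than $\varepsilon_a$. So at most $2(a+1)^2$ of these occur before $t_a$ is next reset for another reason. Hence $a$ is rebuilt $O(\rho(a+1)^5)$ times in any period in which no proper ancestor is rebuilt.

Charge a rebuild of $a$ to the shortcuts with labels in $I_a$ emitted since the last rebuild of a proper ancestor, or since the start if there was none. Each is charged $O(1)$. A shortcut with label $j$ is charged in total $\sum_{a\le j}O(\rho(a+1)^5)=O(\rho(j+1)^6)$. By (14), the sum of all charges is
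$$O(\rho m)\sum_j(j+1)^6\,2^{-j}=O(\rho m).\qquad∎$$

### Proof of Proposition 3

At the end of a round, take the stored arcs, together with an arc from each token to the server it holds. Their boundary is
$$\sum_{r\text{ arrived}}[r]-\sum_{s\in U}[s],$$
where $U$ is the set of servers that are matched in $M$ or held by a token.

Add an incoming stub at each arrived request and an outgoing stub at each server of $U$. Every vertex now has equally many incoming and outgoing items. Pair them at each vertex. This splits the arcs into closed walks and walks from the requests to distinct servers.

Output the matching given by the endpoints of these walks. By the triangle inequality and Lemmas 7 and 9, it costs $O(km)$.

Between rounds, keep every pair whose two members survive, and pair the remaining items arbitrarily. A request changes its server only if its walk loses an arc or a stub. The walks are disjoint, so by Lemmas 7 and 9 there are $O(\rho m)$ reassignments. ∎

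## 7. The lower bound

Fix integers $k,\rho\ge1$. Put $K=k+18$ and $w_j=K^j$ for $j\ge0$. Define nondecreasing functions $f_i$, with $f_i(a)\ge a$, by
$$f_0(a)=a,\qquad f_{i+1}(a)=g_i^{(36\rho K^a)}(a),\quad\text{where } g_i(x)=f_i(x+2).$$
Let $L\ge f_k(0)$. We choose its exact value below.

### The instance

The space is $\mathbb R^L$ with the $\ell_\infty$ metric. There is one server at each point of
$$U_0=\prod_{j=1}^L\{1,\dots,w_j\}.$$
Put $n_0=|U_0|$. Draw independent uniform signs $\sigma_1,\dots,\sigma_L$. The requests arrive in stages.

- In stage $0$, one request arrives at each point of $\prod_j\{\frac32,\frac52,\dots,w_j-\frac12\}$.
- In stage $j\ge1$, remove from $U_{j-1}$ the layer $x_j=1$ if $\sigma_j=1$, and the layer $x_j=w_j$ otherwise. Call the remainder $U_j$. One request arrives at each removed point.

There are $n_0$ requests. Match each stage-0 request $x$ to $x+\sigma/2\in U_L$, and every other request to its own location. This *reference matching* shows that the optimum is always at most $n_0/2$.

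Fix an algorithm with amortized recourse $\rho$. In this section, $M_t$ is its matching after stage $t$. For $1\le j\le t\le L$, we claim that
$$\sum_{(r,s)\in M_t}\sigma_j(s_j-r_j)\ge n_0/3,\tag{15}$$
where $r_j,s_j$ denote coordinates.

For the reference matching restricted to the arrived requests, the sum is $\frac{n_0}2\prod_i(1-1/w_i)\ge n_0(\frac12-\frac1K)$. The sum depends only on which servers are used. After stage $t$, at most $\sum_{i>t}n_0/w_i\le2n_0/w_{t+1}$ servers are unused, and exchanging one server changes the sum by at most $w_j$. So the sum is at least $n_0(\frac12-\frac3K)\ge n_0/3$.

Let $\omega_t(a)$ be the expected total length of the edges of $M_t$ longer than $w_a$, divided by $n_0$. The expectation is over the signs and the algorithm's coins.

**Lemma 10.** If $0\le i\le k$, $a\ge0$ and $f_i(a)\le L$, then $\omega_t(a)\ge i/8$ for some $t\in[a,f_i(a)]$.

*Proof.* The case $i=0$ is trivial. To pass from $i$ to $i+1$, put $q=36\rho w_a$ and $t_0=a$. Applying the induction hypothesis repeatedly gives deterministic stages $t_1,\dots,t_q\le f_{i+1}(a)$ with
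$$t_{p-1}+2\le t_p\le g_i(t_{p-1}),\qquad \omega_{t_p}(t_{p-1}+2)\ge i/8.$$

Call an edge *short* if its length is at most $w_a$. In expectation, the algorithm inserts or deletes at most $(2\rho+1)n_0\le3\rho n_0$ edges. So for some $p$, the short edges of $M_{t_{p-1}}\triangle M_{t_p}$ have expected total length at most $3\rho n_0w_a/q=n_0/12$.

Put $j=t_{p-1}+1$ and $t=t_p$. We split the expectation of the sum in (15) by edge length.

- The matching $M_{j-1}$ is independent of $\sigma_j$, so the corresponding sum over its short edges has mean zero. Hence the short edges of $M_t$ contribute at most $n_0/12$.
- An edge longer than $w_{j+1}$ contributes at most $w_j$, which is at most $1/K$ of its length.
- Every other edge contributes at most its length.

Therefore
$$\tfrac13\le\tfrac1{12}+\tfrac1K\,\omega_t(j+1)+\big(\omega_t(a)-\omega_t(j+1)\big).$$
Since $\omega_t(j+1)\ge i/8$ and $i\le K$, this gives $\omega_t(a)\ge\frac14+(1-\frac1K)\frac i8\ge\frac{i+1}8$. ∎

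### Proof of Theorem 2

Lemma 10 with $i=k$ and $a=0$ gives a stage with expected cost at least $kn_0/8$. So the competitive ratio is at least $k/4$. It remains to bound $n_0$.

Put $x_0=\rho+K$. We claim that $f_i(x)\le A_{2i+3}(x)$ for $x\ge x_0$. This is clear for $i=0$. For the inductive step, put $p=2i+3$ and $q=36\rho K^x$. Then $g_i\le A_p^{(2)}$ on $[x_0,\infty)$, and
$$x\le2q\le72x^{x+1}\le2^{2^x}\le A_3(x).$$
It follows that
$$f_{i+1}(x)\le A_p^{(2q)}(x)\le A_{p+1}(2q)\le A_{p+1}(A_{p+1}(x))\le A_{p+2}(x),$$
which proves the claim.

We may therefore take $L=A_{2k+3}(x_0)$. Since $L\ge K\ge19$ and $x_0\le A_{2k+17}(\rho)$,
$$n_0\le L^{L^2}\le2^{2^L}\le A_3(L)\le A_{2k+4}(x_0)\le A_{2k+18}(\rho).$$

If $\alpha(\rho,n)\ge21$, choose $k=\lfloor(\alpha(\rho,n)-19)/2\rfloor$. Then $n_0<n$, and the ratio is at least $k/4=\Omega(\alpha(\rho,n))$. Otherwise the trivial lower bound of $1$ suffices. ∎

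The dimension of this instance grows with $k$. Whether a constant ratio and constant amortized recourse can be achieved together on the line remains open.
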